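# Convergence to a single hydrostatic equilibrium and generic stable stratification for viscous fluids without density diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous incompressible fluid under gravity whose density is transported without diffusion. We prove that the density of every finite-energy weak solution converges weakly, as $t\to\infty$, to a single hydrostatic profile. This holds for the Boussinesq, inhomogeneous Navier–Stokes and Stokes-transport systems, in two and three dimensions, in channels, cylinders and simply connected domains. No smallness or regularity is assumed. For the two-dimensional Boussinesq system and for Stokes-transport, we also prove that the limit is stably stratified for all data outside a meagre set.

## 1. Introduction

Let $d\in\{2,3\}$ and write $x=(x_h,z)$ with $z=x_d$. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,
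$$
$$
\partial_t(mu)+\operatorname{div}(mu\otimes u)-\operatorname{div}(2\mu\,\mathbb Du)+\nabla p=-\rho e_d, \tag{1.1}
$$

where $\mathbb Du$ is the symmetric gradient. This includes three models:

- **(B)** Boussinesq without diffusion: $m=1$, $\mu=\nu>0$.
- **(INS)** Inhomogeneous Navier–Stokes: $m=\rho\ge0$, with $\mu=\mu(\rho)$ continuous and positive.
- **(ST)** Stokes-transport: $m=0$, $\mu=\nu>0$.

Every density $\rho(z)$ with $u=0$ is a steady state. The energy inequality drives a solution towards this infinite-dimensional family. It gives only square integrability of $u$ in time, so it does not prevent the solution from drifting along the family forever. We address two questions: does the density converge, and does the heavy fluid end up at the bottom?

### 1.1 Previous results

**Large data.** For (B) in two dimensions, Doering, Wu, Zhao and Zheng [8] proved that $u\to0$ in $H^1$ and that the flow approaches hydrostatic balance in a weak sense, under stress-free conditions. The no-slip case is due to Kukavica, Massatt and Ziane [17] and Aydın, Kukavica and Ziane [2]. The Navier-slip case is due to Bleitner, Carlson and Nobili [4]. These results show that weak limit points of $\rho(t)$ are hydrostatic, but not that the limit point is unique.

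**Conditional convergence.** Tao, Wu, Zhao and Zheng [22] obtain convergence in a periodic setting by assuming a uniform-in-time bound. Aydın and Jayanti [1] give a necessary and sufficient condition for strong convergence. Jiang and Wang [15, 16] study relaxation for (B) and (INS) in two dimensions. In the periodic channel, [16] obtains the decreasing rearrangement as the limit if the horizontal mean is eventually monotone and the density stays bounded in some $H^s$, $s>0$.

**Small data.** Convergence for small smooth perturbations of stable profiles was proved by Dalibard, Guillod and Leblond [7] for (ST) and by Park [21] for (B). The general problem is raised in the remarks after Theorem 1.1 of [7]:

> "Some weak convergence up to extraction toward a stationary state could be proven, but the limit might be a non-trivial $\omega$-limit set in general. In any case, it is not clear whether convergence to the rearranging steady-state holds."

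### 1.2 Setting

The domain $\Omega$ is one of the following:

- **(D1)** the channel $\mathbb T^{d-1}\times(0,1)$;
- **(D2)** a cylinder $\Sigma\times(0,1)$, with $\Sigma\subset\mathbb R^{d-1}$ a bounded connected Lipschitz domain;
- **(D3)** a bounded simply connected domain with $C^\infty$ boundary.

Let $V$ be the space of divergence-free $H^1$ fields with zero trace (no-slip), or with zero normal trace (slip). The viscous term is a bilinear form $\mathfrak a_t$ on $V$, about which we assume only

$$|\mathfrak a_t(u,w)|\le C\|u\|_{H^1}\|w\|_{H^1},\qquad \mathfrak a_t(u,u)\ge c\|u\|_{H^1}^2 .$$

This covers no-slip conditions, where $\mathfrak a_t(u,w)=\int2\mu\,\mathbb Du:\mathbb Dw$. It also covers Navier conditions with positive friction and stress-free conditions in a rectangle.

A *finite-energy weak solution* consists of $\rho\in L^\infty((0,\infty)\times\Omega)$, weak-$*$ continuous for $t\ge0$, and $u\in L^2_{\rm loc}([0,\infty);V)$. They satisfy, in $\mathcal D'(0,\infty)$,

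$$\frac d{dt}\int\rho\varphi=\int\rho u\cdot\nabla\varphi\qquad(\varphi\in H^1(\Omega)),\tag{1.2}$$

$$\frac d{dt}\int mu\cdot w-\int mu\otimes u:\nabla w+\mathfrak a_t(u,w)=-\int\rho w_d\qquad(w\in V).\tag{1.3}$$

They also satisfy, for some $K_0<\infty$ and almost every $t$,

$$\frac12\int m|u|^2(t)+\int_0^t\mathfrak a_s(u,u)\,ds\le K_0-\int_0^t\!\!\int\rho u_d.\tag{1.4}$$

For example, Lions's global weak solutions of (INS) [20], which allow vacuum and density jumps, belong to this class.

We call $\rho_*\in L^\infty(\Omega)$ *hydrostatic* if $\rho_*e_d$ is a gradient. In that case $\nabla_h\rho_*=0$. We call it *stable* if, in addition, $\partial_z\rho_*\le0$ in $\mathcal D'(\Omega)$, and *unstable* otherwise.

### 1.3 New results

**Theorem 1 (convergence).** *For every finite-energy weak solution of (B), (INS) or (ST), there is a hydrostatic density $\rho_\infty$ such that*

$$\rho(t)\overset{*}{\rightharpoonup}\rho_\infty\quad\text{in }L^\infty(\Omega)\qquad\text{as }t\to\infty .$$

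*The convergence is therefore strong in $H^{-s}$ for every $s>0$. In cases (D1) and (D2), the horizontal average $\bar\rho$ moves along a path of finite length:*

$$\int_t^\infty\|\partial_s\bar\rho\|_{H^{-3}(0,1)}\,ds\le C\int_t^\infty\|u\|_{H^1}^2\,ds<\infty.\tag{1.5}$$

For the second theorem we impose **no-slip conditions in a domain of type (D1) or (D3), and consider either (B) with $d=2$ or (ST) with $d=2,3$.** Let $H$ be the $L^2$ closure of $V$, let $\mathbb P$ be the Leray projector, and let $A$ be the Stokes operator. Set

$$
\begin{aligned}
\mathcal X&=D(A)\times L^\infty,& Z&=H\times H^{-1}&&\text{for (B)},\\
\mathcal X&=L^\infty,& Z&=H^{-1}&&\text{for (ST)}.
\end{aligned}
$$

Each datum in $\mathcal X$ generates a unique global solution (see §3.1).

**Theorem 2 (generic stable stratification).** *Let $Y$ be a Fréchet space that embeds continuously in $\mathcal X$ and is dense in $Z$. Let $\mathcal N\subset Y$ be the set of data whose limit $\rho_\infty$ is unstable. Then $\mathcal N$ is meagre in $Y$. If $Y$ is a separable Banach space, then $\mathcal N$ is also null for every Gaussian measure on $Y$ with full support.*

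For (B), one can take $Y=\mathcal X$, or $(H^k\cap V)\times H^k$ with $k\ge2$, or the space of data that are smooth up to the boundary. An exceptional set is unavoidable, because unstable equilibria are themselves solutions.

**Corollary 3.** *In the setting of Theorem 2, every solution satisfies exactly one of the following.*

1. *$\rho(t)\to\rho_\infty$ in $L^p$ for every $p<\infty$.*
2. *$\|\rho_\infty\|_{L^2}<\|\rho_0\|_{L^2}$, and $\|\rho(t)\|_{H^s}\to\infty$ for every $s>0$.*

*Suppose also that $\Omega$ is the channel or is convex, and that the datum lies in $Y\setminus\mathcal N$. Then in case 1 the limit is the decreasing vertical rearrangement of $\rho_0$.*

To my knowledge both theorems are new. Theorem 1 settles the first question quoted from [7]: the weak $\omega$-limit set is always a single point. Corollary 3 gives a partial answer to the second. For generic data no monotonicity hypothesis is needed, and the only possible obstruction is mixing in infinite time. Whether that mixing actually occurs is not decided here.

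### 1.4 The method

The starting point is the idea of Dong, Wu, Xu and Zhu [9], who proved small-data stability for the Boussinesq system with horizontal viscosity and horizontal thermal diffusion. They split $f=\bar f+\tilde f$ into horizontal average and oscillation, a splitting also used in [10]. The averages do not interact with each other, and the oscillations obey a *strong Poincaré inequality* involving only horizontal derivatives. Every nonlinear term is then quadratic in dissipated quantities.

In the channel we have $\bar u_d=0$, and hence

$$\partial_t\bar\rho+\partial_z\overline{\tilde\rho\,\tilde u_d}=0.$$

Without diffusion, the dissipation does not control $\tilde\rho$ in $L^2$. We therefore use the strong Poincaré inequality in a dual form: an oscillation is the horizontal divergence of a field of the same regularity. This makes $g(z)u_d$ the vertical component of an admissible test field for the momentum equation. The flux becomes quadratic in dissipated quantities again. Since we only integrate it in time and never absorb it, no smallness is needed.

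Theorem 2 follows the classical scheme of invariant cones and backward uniqueness for the adjoint equation (compare Henry [14]). The difficulty is that $\rho(t)$ converges only weakly, to a profile that is merely bounded. We build the cone in $H^{-1}$, where weak closeness of the density is enough.

## 2. Proof of Theorem 1

### 2.1 Horizontal slices

A *tube* is a connected component $U$ of $\Omega\cap\{z\in I\}$, with $I$ an open interval, that has the form

$$U=\Psi(\Sigma\times I),\qquad \Psi(y,z)=(\psi(y,z),z).$$

Here $\Sigma$ is a torus or a bounded connected Lipschitz domain, and $\Psi$ is a smooth diffeomorphism of the closures. The lateral boundary $\Psi(\partial\Sigma\times I)$ lies in $\partial\Omega$. For $g\in C_c^\infty(I)$, the function $g(z)\mathbf 1_U$ is smooth in $\Omega$ with bounded derivatives.

**Lemma 2.1.** *Up to a null set, $\Omega$ is a countable union of tubes. If $U$ is a tube and $u\in V$, then $u_d$ has zero integral over almost every horizontal slice of $U$.*

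*Proof.* In cases (D1) and (D2), $\Omega$ is itself a tube. In case (D3), the critical values of $z|_{\partial\Omega}$ form a compact null set, by Sard's theorem. If $\bar I$ avoids this set, Ehresmann's fibration theorem for manifolds with boundary shows that each component of $\Omega\cap\{z\in I\}$ is a tube. This proves the first statement.

For $g\in C_c^\infty(I)$, the field $g(z)\mathbf 1_Ue_d$ is smooth, bounded and curl-free. It equals $\nabla\chi$ for some $\chi\in H^1(\Omega)$. In cases (D1) and (D2) take a primitive of $g$, and in case (D3) use simple connectivity. Thus $\int_Ugu_d=\int_\Omega u\cdot\nabla\chi=0$ for every $g$. ∎

**Lemma 2.2 (dual strong Poincaré inequality).** *Let $U$ be a tube. On the functions $f\in H^1(U)$ with zero integral over almost every slice, there is a linear operator $\mathcal B$, with values in $H^1(U;\mathbb R^{d-1})$, such that*

$$\operatorname{div}_h\mathcal Bf=f,\qquad \mathcal Bf=0\ \text{ on }\Psi(\partial\Sigma\times I),\qquad \|\mathcal Bf\|_{H^1}\le C\|f\|_{H^1}.$$

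*Proof.* Let $\mathcal B_\Sigma:L^2_0(\Sigma)\to H^1_0(\Sigma;\mathbb R^{d-1})$ be a bounded linear right inverse of the divergence on mean-zero functions. This is Bogovskiĭ's operator [11, §III.3]. On an interval it is the primitive, and on a torus it is $\nabla\Delta^{-1}$.

Put $J=\det D_y\psi$ and $F=J\,(f\circ\Psi)$. Then $F\in H^1(I;L^2_0(\Sigma))$, so $\mathcal B_\Sigma F\in H^1(I;H^1_0(\Sigma))$. Define

$$(\mathcal Bf)\circ\Psi=J^{-1}(D_y\psi)\,\mathcal B_\Sigma F.$$

The Piola identity on each slice gives $\operatorname{div}_h\mathcal Bf=f$. The boundary condition and the bound follow from the smoothness of $\Psi$. ∎

We measure the distance from hydrostatic balance by

$$r[\rho]=\sup\Big\{\int\rho w_d:\ w\in V,\ \|w\|_{H^1}\le1\Big\}.$$

**Proposition 2.3 (flux estimate).** *For every tube $U$, $g\in C_c^\infty(I)$, $\rho\in L^2(\Omega)$ and $u\in V$,*

$$\Big|\int_U\rho\,u_d\,g(z)\Big|\le C_U\|g\|_{H^2(I)}\;r[\rho]\;\|u\|_{H^1}.\tag{2.1}$$

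*Proof.* By Lemma 2.1, $\mathcal Bu_d$ is defined. Set

$$w=g(z)\,u-g'(z)\,(\mathcal Bu_d,0)\quad\text{in }U,\qquad w=0\quad\text{in }\Omega\setminus U.$$

Then $w\in H^1(\Omega)$ and $\operatorname{div}w=g'u_d-g'u_d=0$. The trace of $w$ on $\partial\Omega$ is a pointwise scalar multiple of the trace of $u$. Hence $w\in V$, for either boundary condition.

We have $H^2(I)\subset W^{1,\infty}(I)$ and $H^1(U)\subset L^\infty_zL^2_{x_h}$. The second embedding controls the term $g''\mathcal Bu_d$, and we obtain $\|w\|_{H^1}\le C_U\|g\|_{H^2}\|u\|_{H^1}$. Since $w_d=g\mathbf 1_Uu_d$, the left side of (2.1) equals $|\int\rho w_d|$. ∎

### 2.2 The imbalance is square integrable in time

Taking $\varphi=z$ in (1.2) gives $\int_0^t\int\rho u_d=\int z\,(\rho(t)-\rho(0))$, which is bounded in $t$. By (1.4),

$$\int_0^\infty\|u\|_{H^1}^2\,dt<\infty.\tag{2.2}$$

For the rest of this section, constants may depend on this integral and on $\|\rho\|_{L^\infty}$.

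**Lemma 2.4.** *For every $t\ge0$,*

$$r[\rho(t)]^2\le C\int_t^{t+1}\|u\|_{H^1}^2\,ds.$$

*Proof.* Fix $\eta\in C_c^\infty(0,1)$ with $\int\eta=1$, and let $w\in V$ with $\|w\|_{H^1}\le1$. Test (1.3) with $\eta(\cdot-t)$. Since $m$ is bounded and $H^1\subset L^4$,

$$\Big|\int\eta(s-t)\int\rho(s)w_d\,dx\,ds\Big|\le C\int_t^{t+1}\big(\|u\|_{H^1}+\|u\|_{H^1}^2\big)\,ds.$$

For $s\in[t,t+1]$, equation (1.2) with $\varphi=w_d$ gives

$$\Big|\int(\rho(s)-\rho(t))\,w_d\Big|\le\|\rho\|_{L^\infty}\int_t^{t+1}\|u\|_{L^2}.$$

Therefore $r[\rho(t)]\le C(E^{1/2}+E)$, where $E=\int_t^{t+1}\|u\|_{H^1}^2$. By (2.2), $E\le CE^{1/2}$. ∎

### 2.3 Conclusion

Let $U$ be a tube and $\phi\in C_c^\infty(I)$. Apply (1.2) with $\varphi=\phi(z)\mathbf 1_U$, and then (2.1) with $g=\phi'$:

$$\Big|\frac d{dt}\int_U\rho\,\phi(z)\Big|\le C_U\|\phi\|_{H^3}\,r[\rho(t)]\,\|u(t)\|_{H^1}.$$

By Lemma 2.4, Fubini's theorem and the Cauchy–Schwarz inequality,

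$$\int_t^\infty r[\rho(s)]\,\|u(s)\|_{H^1}\,ds\le C\int_t^\infty\|u\|_{H^1}^2\,ds.$$

This proves (1.5). It also shows that $\int_U\rho(t)\phi(z)$ has a limit as $t\to\infty$.

Let $\rho_*$ be a weak-$*$ limit of $\rho(t_n)$ for some $t_n\to\infty$. Since $r[\rho(t)]\to0$, the field $\rho_*e_d$ annihilates $V$. By de Rham's theorem, $\rho_*$ is hydrostatic.

The slices of a tube $U$ are connected, so $\rho_*|_U$ depends only on $z$. It is therefore determined by the numbers $\int_U\rho_*\phi(z)$, and these do not depend on the sequence $t_n$. By Lemma 2.1 there is only one limit point. As $\rho(t)$ is bounded in $L^\infty$, it converges weak-$*$. Convergence in $H^{-s}$ follows from the compact embedding $L^2\subset H^{-s}$. ∎

## 3. An invariant cone near an unstable equilibrium

From now on we work in the setting of Theorem 2. We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the $L^2$ product and norm. The space $H^{-1}$ carries the norm $\|\cdot\|_{-1}$ dual to $\|\nabla\cdot\|_2$ on $H^1_0$. An unmarked norm is the norm of $Z$.

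### 3.1 Regularity

Weak solutions exist by the standard approximation schemes; see [20] and, for (ST), [18]. Every solution with datum in $\mathcal X$ satisfies

$$\|u(t)\|_{L^\infty}\le C,\qquad\|u(t)\|_{C^{1,1/4}}\le C(1+t^{-7/8}),\qquad\lim_{t\to\infty}\|u(t)\|_{W^{1,\infty}}=0,\tag{3.1}$$

where $C$ is uniform on bounded subsets of $\mathcal X$. We recall how this follows from the $L^q$ theory of the Stokes system [11, 12], which applies in smooth bounded domains and in the periodic channel.

For (ST), we have $\|u\|_{C^{1,1/4}}\le C\|u\|_{W^{2,4}}\le C\|\rho\|_{L^4}$. Also $\|u\|_{H^1}\le Cr[\rho(t)]\to0$.

For (B), $u$ solves the two-dimensional Navier–Stokes equations with a force bounded in $L^2$. Hence $u\in L^\infty(0,\infty;V)$ [6], and $u\cdot\nabla u$ is bounded in $L^{3/2}$. Analyticity of the Stokes semigroup and the Gagliardo–Nirenberg inequalities give

$$
\begin{aligned}
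\|e^{-\nu tA}\mathbb Pf\|_{W^{1,4}}&\le Ct^{-11/12}e^{-ct}\|f\|_{L^{3/2}},\\
\|e^{-\nu tA}\mathbb Pf\|_{C^{1,1/4}}&\le Ct^{-7/8}e^{-ct}\|f\|_{L^4}.
\end{aligned}
$$

Duhamel's formula, the first estimate and $u_0\in D(A)$ show that $u$ is bounded in $W^{1,4}$. Then $u\cdot\nabla u$ is bounded in $L^4$, and the second estimate gives the Hölder bound. The function $\|u(t)\|_2^2$ is Lipschitz and integrable on $(0,\infty)$, so it tends to zero.

In both models, interpolation gives the limit in (3.1). Since $u\in L^1_{\rm loc}([0,\infty);W^{1,\infty})$, the density is transported by a measure-preserving bi-Lipschitz flow. So $\rho(t)$ is equimeasurable with $\rho_0$. Uniqueness follows from (3.5) below.

### 3.2 The equation for differences

Consider coefficients $(a,b,q)$ in $L^\infty((0,T)\times\Omega)$. Here $q$ is a scalar, $a$ and $b$ are divergence-free fields, and $a\in L^1(0,T;W^{1,\infty})$ vanishes on $\partial\Omega$. Let $X_{t,s}$ be the flow of $a$ from time $s$ to time $t$. For $\varphi\in H^1_0$,

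$$\|\nabla(\varphi\circ X_{t,s})\|_2\le\Lambda\|\nabla\varphi\|_2,\qquad\Lambda=\exp\int_0^T\|\nabla a\|_{L^\infty}.$$

For (B), we study the following linear system for $\delta=(v,\sigma)$, with test functions $w\in V$ and $\varphi\in H^1_0$:

$$\frac d{dt}(v,w)+\nu(\nabla v,\nabla w)=(b\cdot\nabla w,v)+(v\cdot\nabla w,a)-\langle\sigma,w_d\rangle,\tag{3.2}$$

$$\langle\sigma(t),\varphi\rangle=\langle\sigma(0),\varphi\circ X_{t,0}\rangle+\int_0^t\big(qv(s),\nabla(\varphi\circ X_{t,s})\big)\,ds.\tag{3.3}$$

Equation (3.3) is the Duhamel form of $\partial_t\sigma+\operatorname{div}(a\sigma+qv)=0$. For (ST), we replace (3.2) by $\nu(\nabla v,\nabla w)=-\langle\sigma,w_d\rangle$ and put $\delta=\sigma$.

If $(u,\rho)$ and $(u',\rho')$ are two solutions of (1.1), then $v=u'-u$ and $\sigma=\rho'-\rho$ solve this system with $(a,b,q)=(u,u',\rho')$.

From (3.3),

$$\|\sigma(t)\|_{-1}\le\Lambda\Big(\|\sigma(0)\|_{-1}+\|q\|_{L^\infty}\int_0^t\|v\|_2\Big).\tag{3.4}$$

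For (B), the energy estimate is $\frac d{dt}\|v\|_2^2+\nu\|\nabla v\|_2^2\le C(\|v\|_2^2+\|\sigma\|_{-1}^2)$. For (ST), we have $\|\nabla v\|_2\le C\|\sigma\|_{-1}$. Picard iteration and Gronwall's lemma thus give a unique solution, with $v\in L^2(0,T;V)$, for every $\delta(0)\in Z$.

We may also add a source $(f,\nabla w)$ to (3.2) and replace $qv$ by $qv+h$ in (3.3). The same argument gives

$$\sup_{[0,T]}\|\delta(t)\|\le C\big(\|\delta(0)\|+\|f\|_{L^2_{t,x}}+\|h\|_{L^2_{t,x}}\big).\tag{3.5}$$

For fixed $\nu$ and $\Omega$, the constant depends only on $T$, $\Lambda$ and the $L^\infty$ norms of the coefficients.

Now fix a hydrostatic $\rho_*$ with $\|\rho_*\|_{L^\infty}\le M$. Let $S(t)$ be the solution semigroup on $Z$ for the coefficients $(0,0,\rho_*)$. The next lemma is the reason weak convergence of the density suffices.

**Lemma 3.1.** *Let $\delta_n$ solve the linear system on $[0,N]$ with coefficients satisfying $\|q_n\|_{L^\infty}\le M$ and*

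$$\sup_{[0,N]}\big(\|a_n\|_{W^{1,\infty}}+\|b_n\|_{L^\infty}+\|q_n-\rho_*\|_{-1}\big)\to0 .$$

*Suppose $\delta_n(0)\rightharpoonup\delta_0$ in $Z$, and let $v(t)$ be the velocity associated with $S(t)\delta_0$. Then $\delta_n(t)\rightharpoonup S(t)\delta_0$ for every $t$. Moreover, $v_n(t)\to v(t)$ strongly in $H$ for every $t>0$, and $v_n\to v$ in $L^2(0,N;H)$.*

*Proof.* By (3.5), $\delta_n$ is uniformly bounded. Pass to a subsequence along which $q_nv_n\rightharpoonup j$ in $L^2_{t,x}$. For $\varphi\in C_c^\infty(\Omega)$, we have $\varphi\circ X^n_{t,s}\to\varphi$ in $H^1_0$, uniformly in $s$ and $t$. So (3.3) gives, for every $t$,

$$\sigma_n(t)\rightharpoonup\sigma(t):=\sigma_0-\int_0^t\operatorname{div}j\quad\text{in }H^{-1}.$$

Regard $\sigma_ne_d$ as an element of $V'$. For (B),

$$v_n(t)=e^{-\nu tA}v_n(0)-\int_0^te^{-\nu(t-s)A}(\sigma_n(s)e_d)\,ds+o(1)\quad\text{in }H.$$

For $\tau>0$, the operator $e^{-\nu\tau A}:V'\to H$ is compact and has norm at most $C\tau^{-1/2}$. By dominated convergence, $v_n(t)$ converges strongly for each $t>0$. For (ST), the same conclusion follows from the compactness of $A^{-1}:V'\to H$.

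Call the limit $v$. By boundedness, $v_n\to v$ in $L^2_{t,x}$. Since $q_n\overset*\rightharpoonup\rho_*$, we get $j=\rho_*v$. The limit therefore solves the system with coefficients $(0,0,\rho_*)$ and datum $\delta_0$. By uniqueness, the whole sequence converges. ∎

### 3.3 The unstable subspace

**Lemma 3.2.** *Suppose $\rho_*$ is unstable. Then there are numbers $1<\beta<\alpha$ and a nonzero bounded finite-rank projection $\Pi$ on $Z$, commuting with $S(1)$, such that for all integers $0\le n\le N$,*

$$\|S(n)\Pi\delta\|\le C\alpha^{n-N}\|S(N)\Pi\delta\|,\qquad\|S(n)(1-\Pi)\delta\|\le C\beta^n\|\delta\|.\tag{3.6}$$

*Proof.* We first construct a growing mode by the variational method of Guo and Tice [13]. For $w,w'\in V$, put

$$k(w,w')=-\int\rho_*\,w\cdot\nabla w'_d=-\int\rho_*\,\partial_z(w_dw'_d).$$

The second equality uses $\operatorname{div}w=0$, $\nabla_h\rho_*=0$ and $w\,w'_d\in W^{1,1}_0$. Thus $k$ is symmetric, and $|k(w,w)|\le2M\|w\|_2\|\nabla w\|_2$. By Rellich's theorem, $k(w,w)$ is weakly sequentially continuous on $V$.

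The form $k$ takes a positive value. Indeed, there is a box $Q\times I\subset\Omega$ on which $\rho_*=R(z)$, and a function $0\le\phi\in C_c^\infty(I)$ with $\langle R',\phi\rangle>0$. Let $\chi\in C_c^\infty(I)$ equal $1$ on the support of $\phi$, and put $\zeta=\chi\sqrt{\phi+\epsilon}$. For small $\epsilon>0$ we have $\langle R',\zeta^2\rangle>0$. Take $0\ne\xi\in C_c^\infty(Q)$ and $w=-\xi\zeta'e_1+(\partial_1\xi)\zeta e_d$. Then $w\in V$ and

$$k(w,w)=\|\partial_1\xi\|_2^2\,\langle R',\zeta^2\rangle>0.$$

Recall that $m=1$ for (B) and $m=0$ for (ST). For $\lambda>0$, define

$$\gamma(\lambda)=m\lambda^2+\min_{w\in V,\ \|w\|_2=1}\big(\lambda\nu\|\nabla w\|_2^2-k(w,w)\big).$$

The minimum is attained and is a finite concave function of $\lambda$, so $\gamma$ is continuous. It is negative for small $\lambda$. By the Poincaré inequality it is positive for large $\lambda$. At a zero $\lambda$ of $\gamma$, a minimizer $w$ satisfies

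$$m\lambda^2(w,w')+\lambda\nu(\nabla w,\nabla w')=k(w,w')\qquad(w'\in V).$$

Hence $v=e^{\lambda t}w$ and $\sigma=-\lambda^{-1}e^{\lambda t}\operatorname{div}(\rho_*w)$ form a nonzero solution of the linear system. So $e^\lambda>1$ is an eigenvalue of $S(1)$.

Next, let $P_0(v,\sigma)=(0,\sigma)$ for (B), and $P_0=\mathrm{Id}$ for (ST). Suppose $\delta_n(0)\rightharpoonup0$ and $\delta_n(t)=S(t)\delta_n(0)$. By Lemma 3.1, $v_n(1)\to0$ and

$$\|\sigma_n(1)-\sigma_n(0)\|_{-1}\le M\int_0^1\|v_n\|_2\to0 .$$

Thus $S(1)-P_0$ is compact. The spectrum of $P_0$ lies in $\{0,1\}$. By the analytic Fredholm theorem, the spectrum of $S(1)$ outside the closed unit disc consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $1<\beta<\alpha<e^\lambda$ such that no spectral point has modulus in $[\beta,\alpha]$. Let $\Pi$ be the Riesz projection for the spectrum of modulus greater than $\alpha$. It is real, nonzero and of finite rank. The spectral radius formula, applied to $S(1)$ on $\ker\Pi$ and to its inverse on the range of $\Pi$, gives (3.6). ∎

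### 3.4 The cone

Call a solution *$(\rho_*,M,\varepsilon,T)$-trapped* if $\|\rho_0\|_{L^\infty}\le M$ and

$$\|u(t)\|_{W^{1,\infty}}+\|\rho(t)-\rho_*\|_{-1}\le\varepsilon\qquad\text{for all }t\ge T.$$

**Proposition 3.3.** *Let $\rho_*$ be unstable, with $\|\rho_*\|_{L^\infty}\le M$. There are $\varepsilon>0$ and $\kappa\in(0,1)$, depending on $\rho_*$ and $M$ but not on $T$, such that the difference $\delta$ of any two $(\rho_*,M,\varepsilon,T)$-trapped solutions satisfies*

$$\|\Pi\delta(T)\|\le\kappa\|\delta(T)\|.$$

*Proof.* Let $N\ge1$ be an integer, to be fixed below. For $t\ge T$, let $v^*(s)$ be the velocity associated with $S(s)\delta(t)$. We claim that if $\varepsilon\le1/N$ is small enough, depending on $N$, then

$$
\begin{aligned}
&\|\Pi(\delta(t+N)-S(N)\delta(t))\|+\|v(t+N)-v^*(N)\|_2\\
&\qquad+\int_0^N\|v(t+s)-v^*(s)\|_2\,ds\ \le\ \|\delta(t)\|.
\end{aligned}\tag{3.7}
$$

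Suppose not. After translating time and normalizing, we obtain solutions $\delta_n$ of the linear system that violate (3.7), with $\|\delta_n(0)\|=1$ and coefficients as in Lemma 3.1. Extract a subsequence along which $\delta_n(0)$ converges weakly. Lemma 3.1 applies both to $\delta_n$ and to $S(\cdot)\delta_n(0)$, with the same limit. As $\Pi$ has finite rank, the left side of (3.7) tends to zero. This contradiction proves the claim.

Put $\Theta=\|S(N)\Pi\delta(t)\|$. We have $\|v^*(s)\|_2\le C\|S(\lfloor s\rfloor)\delta(t)\|$. Summing the geometric series in (3.6) gives

$$\|v^*(N)\|_2+\int_0^N\|v^*\|_2\le C\big(\Theta+\beta^N\|\delta(t)\|\big).$$

Combine this with (3.7) and (3.4), in which $\Lambda\le e^{\varepsilon N}\le e$. Together with (3.6) for $n=0$, we obtain a constant $C_0\ge1$, **independent of $N$**, such that

$$
\begin{aligned}
\|\delta(t+N)\|&\le C_0\big(\Theta+\beta^N\|\delta(t)\|\big),\\
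\|\Pi\delta(t+N)\|&\ge\Theta-\|\delta(t)\|,\\
\Theta&\ge C_0^{-1}\alpha^N\|\Pi\delta(t)\|.
\end{aligned}
$$

Set $\kappa=1/(4C_0)$. Fix $N$ so large that $\kappa\alpha^N\ge2C_0\beta^N$, and then fix $\varepsilon$ so that (3.7) holds.

Suppose $\|\Pi\delta(t)\|\ge\kappa\|\delta(t)\|$. Then $\Theta\ge2\beta^N\|\delta(t)\|$. It follows that $\|\Pi\delta(t+N)\|\ge\Theta/2$ and $\|\delta(t+N)\|\le2C_0\Theta$. Therefore

$$\|\Pi\delta(t+N)\|\ge\kappa\|\delta(t+N)\|,\qquad\|\Pi\delta(t+N)\|\ge4\|\Pi\delta(t)\|.$$

If $\|\Pi\delta(T)\|>\kappa\|\delta(T)\|$, iteration gives $\|\Pi\delta(T+jN)\|\ge4^j\|\Pi\delta(T)\|\to\infty$. This is impossible, since both solutions are trapped. ∎

## 4. Pulling the cone back to time zero

Let $\Phi_T:\mathcal X\to Z$ be the nonlinear solution map at time $T$. Fix a datum $x\in\mathcal X$, with solution $(u,\rho)$. Let $L_T:Z\to Z$ be the time-$T$ solution operator of the linear system with coefficients $(u,u,\rho)$.

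**Lemma 4.1.** *For every $y\in\mathcal X$,*

$$s^{-1}\big(\Phi_T(x+sy)-\Phi_T(x)\big)\to L_Ty\quad\text{in }Z\qquad\text{as }s\to0.$$

*Proof.* Let $(u^s,\rho^s)$ be the solution with datum $x+sy$. The difference quotient $\delta^s$ solves the linear system with coefficients $(u,u^s,\rho^s)$ and datum $y$. By (3.1) and (3.5), it is bounded uniformly for $0<|s|\le1$.

Hence $u^s(t)\to u(t)$ in $L^2$ and $\rho^s(t)\to\rho(t)$ in $H^{-1}$. Conservation of the $L^2$ norm gives $\|\rho^s(t)\|_2\to\|\rho(t)\|_2$, so the densities also converge strongly in $L^2$. Thus $u^s-u$ and $\rho^s-\rho$ are uniformly bounded and tend to zero in measure on $(0,T)\times\Omega$.

Let $\delta^0(t)=L_ty$, with velocity $v^0$. Then $\delta^s-\delta^0$ solves the system with coefficients $(u,u^s,\rho^s)$, zero datum, and sources satisfying $|f|\le|u^s-u||v^0|$ and $h=(\rho^s-\rho)v^0$. Both sources tend to zero in $L^2_{t,x}$ by dominated convergence. Now apply (3.5). ∎

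**Lemma 4.2.** *The operator $L_T$ has dense range.*

*Proof.* For (ST), $v$ is a bounded linear function of $\sigma$. Equation (3.3) can then be solved backward in time by the same Picard iteration, so $L_T$ is invertible.

For (B), we prove backward uniqueness for the adjoint system, using the weight of Lions and Malgrange [19]. (Backward uniqueness for the nonlinear periodic system is studied in [3].)

*Step 1: duality.* Let $(w_T,\varphi_T)\in H\times H^1_0=Z'$ annihilate the range of $L_T$. Solve, backward from $w(T)=w_T$, the system

$$
\begin{aligned}
\partial_tw-\nu Aw&=-\mathbb P\big[2(\mathbb Dw)u+\rho\nabla\varphi\big],\\
\varphi(t)&=\varphi_T\circ X_{T,t}-\int_t^Tw_2(s)\circ X_{s,t}\,ds.
\end{aligned}\tag{4.1}
$$

Since $u$ and $\rho$ are bounded, the energy estimate and Picard iteration give a solution with $w\in C([0,T];H)\cap L^2(0,T;V)$ and $\varphi\in L^\infty(0,T;H^1_0)$. The right side of the first equation lies in $L^2(0,T;H)$. Hence $w\in H^1(0,T';H)\cap L^2(0,T';D(A))$ for every $T'<T$.

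Let $(v,\sigma)(t)=L_t\delta_0$, with $\delta_0\in Z$ arbitrary. From (3.2) and (4.1),

$$(v(T),w_T)-(v(0),w(0))=-\int_0^T\big[\langle\sigma,w_2\rangle+(\rho v,\nabla\varphi)\big]\,dt.$$

From (3.3) and Fubini's theorem,

$$\langle\sigma(T),\varphi_T\rangle-\langle\sigma(0),\varphi(0)\rangle=\int_0^T\big[\langle\sigma,w_2\rangle+(\rho v,\nabla\varphi)\big]\,dt.$$

Adding these identities shows that $(w(0),\varphi(0))$ annihilates every $\delta_0$. So $w(0)=0$ and $\varphi(0)=0$. Consequently $\varphi(t)=\int_0^tw_2(s)\circ X_{s,t}\,ds$, and for some $K>0$,

$$\|\partial_tw-\nu Aw\|_2\le K\Big(\|\nabla w(t)\|_2+\int_0^t\|\nabla w\|_2\,ds\Big).\tag{4.2}$$

*Step 2: $w$ vanishes.* Let $[0,t_0]$ be the maximal initial interval on which $w=0$, and suppose $t_0<T$. Choose

$$0<\ell<\min\{1,\ T-t_0,\ \nu/(32K^2)\}.$$

Translate time so that $t_0=0$. Inequality (4.2) remains valid.

Take a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\ell/2]$ and $\chi(\ell)=0$. For $\tau\ge\ell^{-2}$, put

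$$\omega(t)=e^{\tau(\ell-t)^2/2},\qquad W=\chi\omega w,\qquad A_\tau=\nu A-\tau(\ell-t).$$

Then

$$G:=\partial_tW-A_\tau W=\chi\omega\,(\partial_tw-\nu Aw)+\chi'\omega w .$$

We have $W(0)=W(\ell)=0$ and $\frac d{dt}(A_\tau W,W)=2(A_\tau W,\partial_tW)+\tau\|W\|_2^2$. Therefore

$$\int_0^\ell\|G\|_2^2=\int_0^\ell\big(\|\partial_tW\|_2^2+\|A_\tau W\|_2^2+\tau\|W\|_2^2\big).$$

Also $\nu\|\nabla W\|_2^2\le\|A_\tau W\|_2\|W\|_2+\tau\ell\|W\|_2^2$. It follows that

$$\nu\int_0^\ell\|\nabla W\|_2^2\le(\ell+\tau^{-1/2})\int_0^\ell\|G\|_2^2\le2\ell\int_0^\ell\|G\|_2^2.\tag{4.3}$$

Since $\chi\omega$ is nonincreasing, $\chi(t)\omega(t)\int_0^t\|\nabla w\|_2\le\int_0^t\|\nabla W\|_2$. So (4.2) gives

$$\int_0^\ell\|G\|_2^2\le8K^2\int_0^\ell\|\nabla W\|_2^2+C\,\omega(\ell/2)^2,$$

with $C$ independent of $\tau$. By the choice of $\ell$, the first term on the right can be absorbed in (4.3). We conclude that

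$$\omega(\ell/4)^2\int_0^{\ell/4}\|\nabla w\|_2^2\le C\,\omega(\ell/2)^2 .$$

Letting $\tau\to\infty$ gives $w=0$ on $[0,\ell/4]$, which contradicts maximality.

Thus $w=0$ on $[0,T]$, and hence $\varphi=0$. In particular $(w_T,\varphi_T)=0$, so the range of $L_T$ is dense. ∎

## 5. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.**

*A countable cover.* Fix $M\in\mathbb N$. The unstable hydrostatic densities bounded by $M$ form a separable metric space in the $H^{-1}$ norm. Around each such $\rho_*$, take the open ball of radius $\varepsilon(\rho_*,M)/2$, with $\varepsilon$ from Proposition 3.3. Countably many of these balls cover the space. Denote their centres by $\rho_{M,j}$ and their radii by $\varepsilon_{M,j}/2$.

For each integer $T\ge1$, let $F_{M,j,T}\subset Y$ be the set of data whose solution is $(\rho_{M,j},M,\varepsilon_{M,j},T)$-trapped. By Theorem 1 and (3.1),

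$$\mathcal N\subset\bigcup_{M,j,T}F_{M,j,T}.$$

This step uses convergence of the whole trajectory. Convergence along a subsequence would not give trapping.

*Each set $F=F_{M,j,T}$ is nowhere dense.* By (3.5), each map $\Phi_t:Y\to Z$ is continuous. The $W^{1,\infty}$ norm is lower semicontinuous under $L^2$ convergence. Hence $F$ is closed in $Y$.

Let $\Pi$ and $\kappa$ be associated with $(\rho_{M,j},M)$, and put

$$\mathcal C=\{\delta\in Z:\ \|\Pi\delta\|>\kappa\|\delta\|\}.$$

This cone is open and invariant under multiplication by nonzero scalars. It is nonempty because $\Pi\ne0$ and $\kappa<1$.

Let $x\in F$, and let $L_T$ be the linearization at $x$. By Lemma 4.2 and the density of $Y$ in $Z$, the set

$$O_x=\{y\in Y:\ L_Ty\in\mathcal C\}$$

is open and nonempty. If $y\in O_x$, Lemma 4.1 gives $\Phi_T(x+sy)-\Phi_T(x)\in\mathcal C$ for all small $s\ne0$. By Proposition 3.3,

$$x+sy\notin F\qquad\text{for all sufficiently small }s\ne0.\tag{5.1}$$

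So $F$ has empty interior, and $\mathcal N$ is meagre.

*Gaussian measures.* Let $Y$ be a separable Banach space carrying a Gaussian measure with full support. Its Cameron–Martin space is dense in $Y$, and its conditional measures on lines in any nonzero Cameron–Martin direction are nondegenerate Gaussians [5]. Choose nonzero Cameron–Martin vectors $y_i$ that are dense in $Y$.

Each $O_x$ contains some $y_i$. By (5.1), $F$ is therefore the union of the sets

$$F^{i,n}=\{x\in F:\ x+sy_i\notin F\ \text{ for }0<|s|\le1/n\}.$$

Each $F^{i,n}$ is Borel, because its complement in $F$ is a countable union of closed sets. It meets every line parallel to $y_i$ in a countable set, so it has measure zero. Hence $F$ is null, and so is $\mathcal N$. ∎

**Proof of Corollary 3.** We know that $\rho(t)\rightharpoonup\rho_\infty$ in $L^2$ and that $\|\rho(t)\|_2=\|\rho_0\|_2$.

If $\|\rho_\infty\|_2=\|\rho_0\|_2$, the convergence is strong in $L^2$. By boundedness it is strong in every $L^p$ with $p<\infty$, and $\rho_\infty$ is equimeasurable with $\rho_0$.

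Otherwise, no sequence $\rho(t_n)$ with $t_n\to\infty$ converges strongly in $L^2$. By Rellich's theorem, no such sequence is bounded in $H^s$ for any $s>0$. This is case 2.

In the channel or in a convex domain, a stable hydrostatic density is a nonincreasing function of $z$ alone. The only such function equimeasurable with $\rho_0$ is the decreasing vertical rearrangement of $\rho_0$. ∎
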